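\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\tw}{\widetilde{\omega}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title[White noise for the quadratic Schr\"odinger system on $\T^2$]{Invariance of white noise for the quadratic Schr\"odinger system on the two-dimensional torus}
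\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35R60, 37L40, 60H40}
\keywords{Second-harmonic generation, white noise, invariant measure, gauge transform, renormalization}

\begin{document}

\begin{abstract}
We construct a global flow preserving white noise for the second-harmonic generation system on $\T^2$, for every nonzero dispersion ratio in the non-resonant range $\kappa<\frac12$. The flow is the limit in probability of the full sequence of Galerkin approximations with two logarithmically divergent counterterms. Without these counterterms, the approximations become linear and tend to zero as space-time distributions. The data lie below the scaling-critical space, and no integrable structure is used. A gauge transform built from the data removes the singular quadratic interaction, and random tensor estimates allow us to solve the gauged system by contraction.
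\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem and main results}
We study the system of second-harmonic generation on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\tag{SHG}\label{SHG}
i\partial_tu+\Delta u=\overline uv,\qquad
i\partial_tv+\kappa\Delta v+\theta v=u^2 .
\end{equation}
Here $u$ and $v$ are complex-valued, $\kappa\ne0$ is the \emph{dispersion ratio}, and $\theta\in\R$ is the \emph{phase mismatch}.

The system describes a light wave and its second harmonic in a quadratic medium; see \cite{BDST} for a survey. It is Hamiltonian and conserves the mass $\int(|u|^2+|v|^2)$. It should therefore preserve \emph{white noise}, the law $\mu$ of
\begin{equation}\label{data}
u_0=\sum_{k\in\Z^2}g_{(1,k)}e^{ik\cdot x},\qquad v_0=\sum_{k\in\Z^2}g_{(2,k)}e^{ik\cdot x},
\end{equation}
where the $g_{(a,k)}$ are independent standard complex Gaussians. The difficulty is to define a flow for such data.

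Scaling indicates how rough they are. For $\theta=0$, the dilation $(u,v)\mapsto\ell^2(u,v)(\ell^2t,\ell x)$ gives the critical Sobolev exponent $-1$. Almost surely, \eqref{data} belongs to $\HH^\sigma=H^\sigma(\T^2)^2$ only for $\sigma<-1$. White noise thus lies just below the critical space. It also sits exactly at the probabilistic scaling exponent of Deng, Nahmod and Yue \cite{DNY1,DNY2} for quadratic Schr\"odinger nonlinearities.

In one dimension, white noise dynamics has been constructed by two kinds of methods. Integrability gives the invariance for KdV on the circle \cite{QV} and on the line \cite{KMV}. Perturbative arguments give it for periodic KdV \cite{Oh} and for the cubic fourth-order Schr\"odinger equation \cite{OTW}. The defocusing cubic Schr\"odinger equation on the circle is the subject of the recent preprint \cite{NLS}. In two dimensions, stationary white noise solutions have been obtained by compactness, and without uniqueness, for the Euler equation \cite{AC,Fl} and for the continuous resonant equation \cite{GHT}. Strong solutions are known for Gibbs measures \cite{Bo96,DNY1,Seong}, under which the Schr\"odinger field is one derivative smoother than \eqref{data}.

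The known results for quadratic Schr\"odinger equations also stop short of \eqref{data}. The Cauchy problem for \eqref{SHG} was studied in \cite{HOT,Barbosa}, and Correia and Deiga \cite{CD} found the sharp range of Sobolev exponents on the line, up to endpoints. For scalar equations on $\T^2$, Liu proved local well-posedness in $H^s$, $s>-\frac23$, for the nonlinearity $\overline u^2$ \cite{Liu1}, and almost sure local well-posedness for $|u|^2$ with Gaussian data of regularity above $-\frac12$ \cite{Liu2}. To our knowledge, no flow preserving white noise has been constructed for a nonlinear Schr\"odinger equation or system on $\T^2$.

We construct one when $\kappa<\frac12$. In this range the three-wave resonance function
\begin{equation}\label{Omega}
\Omega(p,q)=|p|^2+|q|^2-\kappa|p+q|^2+\theta
\end{equation}
is coercive. Let $\Pi_\ld$, $\ld\in\mathbb N$, be the projection onto the frequencies $|k|\le\ld$. For $\theta>0$, consider the renormalized Galerkin system
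\begin{equation}\tag{SHG$_\ld$}\label{SHGl}
\begin{cases}
i\partial_tu+\Delta u=\Pi_\ld(\overline uv)-c^u_\ld u,\\
i\partial_tv+\kappa\Delta v+\theta v=\Pi_\ld(u^2)+c^v_\ld v,\\
(u,v)(0)=\Pi_\ld(u_0,v_0),
\end{cases}
\end{equation}
with
\begin{equation}\label{counter}
c^u_\ld=\sum_{|q|\le\ld}\frac1{(1-\kappa)|q|^2+\theta},\qquad
c^v_\ld=\sum_{|q|\le\ld}\frac2{2|q|^2+\theta}.
\end{equation}
Both constants grow like $\log\ld$.

\begin{theorem}\label{thm:main}
Fix $\kappa<\frac12$ with $\kappa\ne0$, $\theta>0$ and $\sigma<-1$. There is a measurable map $(u_0,v_0)\mapsto(u,v)(t)=\Theta_t(u_0,v_0)$ from $\HH^\sigma$ to $C(\R;\HH^\sigma)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $T>0$, the solutions of \eqref{SHGl} converge to $(u,v)$ in $C([-T,T];\HH^\sigma)$, in $\mu$-probability, as $\ld\to\infty$.
\item[(ii)] Each $\Theta_t$ preserves $\mu$. For all $t,t'\in\R$, we have $\Theta_{t+t'}=\Theta_t\circ\Theta_{t'}$ almost surely.
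\item[(iii)] There are deterministic real Fourier multipliers $\rho^u,\rho^v$, with symbols $O(\log(2+|k|))$, such that almost surely
\[
u-e^{it(\Delta-\rho^u)}u_0,\quad v-e^{it(\kappa\Delta+\theta-\rho^v)}v_0\ \in\ C(\R;H^s(\T^2))\qquad\text{for all }s<0.
\]
\item[(iv)] With positive probability, $t\mapsto\int_{\T^2}v(t)\,dx$ is not of class $C^1$. In particular, $\Theta_t$ is not the flow of a linear system with constant coefficients.
\end{enumerate}
\end{theorem}

Our second result shows that the counterterms cannot be omitted.

\begin{theorem}\label{thm:triv}
Fix $\kappa$ and $\sigma$ as above, and $\theta_0\in\R$. Let $(u^\ld,v^\ld)$ solve \eqref{SHGl} with $\theta$ replaced by $\theta_0$ and with $c^u_\ld,c^v_\ld$ replaced by $0$. There are deterministic numbers $p_\ld,q_\ld\to+\infty$ such that, for every $T>0$,
\[
\big(e^{itp_\ld}u^\ld,\ e^{-itq_\ld}v^\ld\big)\longrightarrow\big(e^{it\Delta}u_0,\ e^{it(\kappa\Delta+\theta_0)}v_0\big)
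\]
in $C([-T,T];\HH^\sigma)$, in $\mu$-probability. Consequently, $(u^\ld,v^\ld)$ tends to $0$ in probability as a space-time distribution.
\end{theorem}

\begin{remark}
(i) The left-hand sides of \eqref{SHGl} converge as distributions, and hence so do the renormalized products on the right. In this sense $(u,v)$ solves \eqref{SHG}.

(ii) The rotation $(u,v)\mapsto(e^{ict}u,e^{2ict}v)$ removes one counterterm, but it leaves $2c_\ld^u+c^v_\ld$ unchanged. Thus the renormalization is a divergent shift of the phase mismatch. The condition $\theta>0$ only fixes the finite part of this shift.

(iii) A logarithmic counterterm also occurs for the Schr\"odinger equation with a white noise potential \cite{DW}. For a result in the spirit of Theorem~\ref{thm:triv} for stochastic wave equations, see \cite{OOR}.
\end{remark}

\begin{remark}
For $\kappa\ge\frac12$, the function $\Omega$ is no longer coercive, and our method does not apply. The case $\kappa=0$ is excluded because we use the dispersion of $v$.
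\end{remark}

\subsection{Overview of the method}
As in Bourgain's work \cite{Bo96}, we write the solution as an explicit random term plus a smoother remainder. In the interaction representation, the system has the form
\[
\partial_ty=B(y,y)+\text{(linear terms)},\qquad y(0)=z,
\]
where $z$ is the noise. The remainder should lie in $X^{s,b}$, with $s$ slightly negative and $b$ slightly above $\frac12$. At frequency $N$, multiplication by $z$ costs a factor $N$, while non-resonance gains at best $N^{-1}$. This leaves no room for a contraction.

We remove this interaction by a normal form \cite{Shatah,BIT}. Let $D$ be the time primitive of $B$, restricted to interactions above a frequency $L$. Chapouto, Correia and Ramos \cite{CCR1,CCR2} showed that the implicit gauge transform $y=f+D(f,f)$ eliminates all the boundary terms of an infinite normal form expansion, and \cite{CD} applies it to \eqref{SHG} on the line. We use this transform, linearized at $f=z$:
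\[
y=z+D(z,z)+(1+A)w,\qquad A=2D(z,\cdot).
\]
As in \cite{CCR2}, the frequency threshold supplies the smallness needed to invert $1+A$.

Three new issues arise for white noise. First, the Gaussian contractions of the cubic terms diverge. They determine \eqref{counter}, and their finite part has to be included in the dispersion relation. Second, the roughest terms of the equation for $w$ do not lie in a space on which $A$ is bounded. We apply $A$ to them by hand, which produces a second divergence that the \emph{same} counterterm cancels. Third, the cubic terms that are linear in $w$ are again borderline. A random tensor estimate \cite{DNY2} gains a power of the frequency for all of them except one resonant family, which we bound directly.

All our bounds are uniform for large $\theta$. Omitting the counterterms amounts to letting $\theta\to\infty$, and this gives Theorem~\ref{thm:triv}.

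\subsection{Organization and notation}
Section~\ref{sec:prelim} derives the gauged system, and Section~\ref{sec:est} estimates its terms. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}(i)--(iii) and Theorem~\ref{thm:triv}. Part (iv) of Theorem~\ref{thm:main} is proved in Appendix~\ref{app}.

We set $\jb k=(1+|k|^2)^{1/2}$. The letters $K,L,M,N$ denote dyadic integers. We fix $0<\eps\le10^{-3}$, and $\nu>0$ denotes an exponent that can be taken arbitrarily small and may change from line to line. For a random variable $F\ge0$, we write $F\preceq c$ if $\|F\|_{L^p(\mu)}\les c$ for every $p<\infty$. Implicit constants may depend on $\kappa,\eps,\nu,p$ and on a positive lower bound for $\theta$. They do not otherwise depend on $\theta$, nor on $\ld$ or $L$. Finally, $\chi\in C_c^\infty((-2,2))$ is a fixed cutoff equal to $1$ on $[-1,1]$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mode formalism}
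A \emph{mode} is a pair $m=(a,k)\in\M=\{\pm1,\pm2\}\times\Z^2$, with \emph{charge} $a$ and \emph{frequency} $k$. We write $m_j=(a_j,k_j)$, $m'=(a',k')$, and $\M_\ld=\{m\in\M:|k|\le\ld\}$. The \emph{size} of a finite family of modes is the least dyadic $N\ge1$ that bounds the moduli of all their frequencies. A \emph{triad} is a triple of modes in $\M_\ld$ with $m=m_1+m_2$. Sums written $\sum_{m=m_1+m_2}$ run over triads. We let $h^s$ be the space of sequences on $\M$ with norm $\|\jb k^sf_m\|_{\ell^2}$.

Put $U_{(1,k)}=\widehat u(k)$, $U_{(2,k)}=\widehat v(k)$ and $U_{-m}=\overline{U_m}$. We extend $g$ in the same way, so that $\E[g_mg_{m'}]$ equals $1$ if $m+m'=0$ and $0$ otherwise. Define
\[
\kappa_{\pm1}=\pm1,\qquad\kappa_{\pm2}=\pm\kappa,\qquad
\omega_{(\pm1,k)}=\pm|k|^2,\qquad\omega_{(\pm2,k)}=\pm(\kappa|k|^2-\theta).
\]
Up to sign and order, the charges in a triad satisfy $2=1+1$ or $1=2+(-1)$. Hence
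\begin{equation}\label{kappas}
\kappa_{a_1}+\kappa_{a_2}\ne0\qquad\text{whenever }a_1+a_2\in\{\pm1,\pm2\}.
\end{equation}
On a triad of size $N$, the phase $\Phi_0(m_1,m_2)=\omega_m-\omega_{m_1}-\omega_{m_2}$ equals $\pm\Omega(p,q)$, where $\pm p,\pm q$ are the frequencies of the two modes of charge $\pm1$. Since $\kappa<\frac12$,
\begin{equation}\label{coercive}
|\Phi_0|\sim N^2+\theta .
\end{equation}
For $m\in\M_\ld$, let
\[
S_m=\frac{a^2}2\sum_{m=m_1+m_2}\frac1{\Phi_0(m_1,m_2)} .
\]
Explicitly, $S_{(1,k)}=\sum_q\Omega(k,q)^{-1}$, $S_{(2,k)}=-2\sum_q\Omega(q,k-q)^{-1}$ and $S_{-m}=-S_m$. In particular, $c^u_\ld=S_{(1,0)}$ and $c^v_\ld=-S_{(2,0)}$. Thus \eqref{SHGl} reads
\begin{equation}\label{ode}
\partial_tU_m=-i(\omega_m-S_{(a,0)})U_m-\frac{ia}2\sum_{m=m_1+m_2}U_{m_1}U_{m_2}.
\end{equation}

This system conserves $\sum|U_m|^2$, so its solutions are global. Its vector field is divergence free, because the quadratic term in the equation for $U_m$ does not contain $U_m$. Let $\Theta^\ld_t$ be its flow, extended by the identity on the frequencies $|k|>\ld$. By Liouville's theorem, $\Theta_t^\ld$ preserves $\mu$.

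\subsection{Deriving the renormalized dispersion}
Set $\rho_m=S_m-S_{(a,0)}$ on $\M_\ld$, and $\rho_m=0$ elsewhere. Let
\[
\tw=\omega+\rho,\qquad\Phi(m_1,m_2)=\tw_{m_1+m_2}-\tw_{m_1}-\tw_{m_2}.
\]

\begin{lemma}\label{lem:phase}
There are dyadic constants $L_0,C_0\ge4$ such that the following hold.
\begin{enumerate}
\item[(i)] $|\rho_m|\les\log(2+|k|)$. For fixed $m$, the number $\rho_m$ converges as $\ld\to\infty$, and it tends to $0$ as $\theta\to\infty$, uniformly in $\ld$.
\item[(ii)] On a triad of size $N\ge L_0$, we have $|\Phi|\sim N^2+\theta$.
\item[(iii)] Let $m_1,\dots,m_4\in\M_\ld$ have sum zero and size $N$, and let $\Psi=\sum\tw_{m_j}$. Then $|\Psi|\les N^2$. If moreover $m_1+m_2\in\M$, the pair $m_3,m_4$ has size at most $M$, and $m_1$ has size at least $C_0M$, then $|\Psi|\sim N^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We compare the sums over $q$ defining $S_m$ and $S_{(a,0)}$. In each of them, the terms with $|q|\le4\jb k$ contribute $O(\log(2+|k|))$, and also $O(\jb k^2/\theta)$. If $|q|>4\jb k$ occurs in both sums, the two terms differ by $O(|k||q|(|q|^2+\theta)^{-2})$. The remaining $q$ satisfy $\ld-|k|<|q|\le\ld$ and $|q|\sim\ld$, so they contribute $O(\ld|k|/(\ld^2+\theta))$. These three bounds give (i). Part (ii) follows from (i) and \eqref{coercive}.

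(iii) Among four charges with sum zero, $2$ and $-2$ occur equally often. So $\theta$ cancels, and $\Psi=\sum\kappa_{a_j}|k_j|^2+O(\log2N)$. Under the extra assumptions, this equals $(\kappa_{a_1}+\kappa_{a_2})|k_1|^2+O(NM)$. We conclude by \eqref{kappas}, taking $C_0$ large.
\end{proof}

Fix $L\ge L_0$. A triad is \emph{high} if its size exceeds $L$, and \emph{low} otherwise. We introduce the time-dependent symmetric bilinear operators
\[
B(f,f')_m=-\frac{ia}2\sum_{m=m_1+m_2}e^{it\Phi}f_{m_1}f'_{m_2},\qquad
D(f,f')_m=-\frac a2\sum_{\substack{m=m_1+m_2\\ \text{high}}}\frac{e^{it\Phi}}{\Phi}f_{m_1}f'_{m_2}.
\]
Write $B=B^{\rm hi}+B^{\rm lo}$ according to the type of the triad. For constant $f,f'$, we have $\partial_tD(f,f')=B^{\rm hi}(f,f')$. In the variable $y_m=e^{it\tw_m}U_m$, equation \eqref{ode} becomes
\begin{equation}\label{inter}
\partial_ty=B(y,y)+iSy,\qquad y(0)=z:=\Pi_\ld g.
\end{equation}
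The noise acts through the two random operators
\[
V=2B(z,\cdot),\qquad A=2D(z,\cdot).
\]

\begin{lemma}\label{lem:contraction}
The operator $\Sigma=\E[AV]$ is diagonal and independent of time, and $\E[VA]=-\Sigma$. The multiplier $r=iS-\Sigma$ satisfies
\begin{equation}\label{r}
|r_m|\les L^3\theta^{-1/4}\jb k^{-1},
\end{equation}
and $r_m$ converges for each $m$ as $\ld\to\infty$.
\end{lemma}

\begin{proof}
In both compositions, the Gaussian $g_{m_1}$ of the outer triad $m=m_1+m_2$ must pair with $g_{-m_1}$. The inner triad is then $m_2=(-m_1)+m$. It has the same size as the outer one, and its phase is $-\Phi(m_1,m_2)$. Symmetrizing in $m_1,m_2$, we get
\[
\Sigma_m=\sum_{\text{high}}\frac{iaa_2}{\Phi}=\frac{ia^2}2\sum_{\text{high}}\frac1\Phi=-\E[VA]_m .
\]
The low triads contribute $O(L^2/\theta)$ to $r_m$, and only if $|k|\le L$. The high triads of size $N\gtrsim\jb k$ contribute $O(N^2(N^2+\theta)^{-2}\log N)=O(\theta^{-1/4}N^{-1})$. This proves \eqref{r}. The last claim follows by dominated convergence.
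\end{proof}

\subsection{The gauged SHG system}
Let $A_M$ be the part of $A$ carried by triads of size $M$. Let $V_N$, $V_{\ge N}$ and $V_{<N}$ be the parts of $V$ in which the Gaussian mode has size equal to $N$, at least $N$, and less than $N$. Define the random functions
\[
Z_2=D(z,z),\qquad Z_3=VZ_2+\Sigma z,\qquad Z_4=B(Z_2,Z_2)+\Sigma Z_2-AZ_3,
\]
and the random operators
\[
H=\sum_MV_{\ge C_0M}A_M,\qquad Q_1=VA+\Sigma-H,\qquad Q_2=2B(Z_2,\cdot),\qquad Q_3=\Sigma A-AH.
\]
We look for a solution of the form
\begin{equation}\label{gauge}
y=z+Z_2+\wt w,\qquad\wt w=(1+A)w .
\end{equation}

\begin{lemma}\label{lem:gauged}
The function \eqref{gauge} solves \eqref{inter} if and only if $(1+A(0))w(0)=-Z_2(0)$ and
\begin{equation}\tag{$\mathcal G$-SHG}\label{GSHG}
(1+A)\big(\partial_tw-Z_3-Hw\big)=\mathcal R(w),
\end{equation}
where
\[
\mathcal R(w)=Z_4+B^{\rm lo}(z,z+2w)+r(z+Z_2+\wt w)+Q_1w+Q_2\wt w+Q_3w+B(\wt w,\wt w).
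\]
\end{lemma}

\begin{proof}
We have $\partial_ty=B^{\rm hi}(z,z+2w)+(1+A)\partial_tw$. On the other hand, expanding $B(y,y)+(\Sigma+r)y$ gives
\[
B(z,z+2w)+Z_3+(H+Q_1)w+B(Z_2,Z_2)+\Sigma Z_2+\Sigma Aw+Q_2\wt w+B(\wt w,\wt w)+ry.
\]
Equate the two expressions and subtract $(1+A)(Z_3+Hw)$ from both sides.
\end{proof}

We record the Wick structure of these objects; see \cite{Janson} for Wick products. The two inputs of a triad never pair, since the output has nonzero charge. Hence $Z_2$ and $Q_2$ are Wick ordered. So is $H$, whose two Gaussian modes have different sizes. By Lemma~\ref{lem:contraction}, $Q_1=\wick{VA}-H$. The two contractions in $VZ_2$ add up to $\E[VA]z$, and so $Z_3=\wick{VZ_2}$.

Thus $H$, $Q_1$, $Q_2$ and $\wick{AV}$ have matrix entries of the form
\begin{equation}\label{form}
T(t)_{mm'}=\sum_{m=m'+m_1+\dots+m_n}h\,e^{it\Psi}\,\wick{g_{m_1}\cdots g_{m_n}},\qquad
\Psi=\tw_m-\tw_{m'}-\sum_j\tw_{m_j},
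\end{equation}
with $n=2$. The coefficient $h=h(m,m',m_1,m_2)$ is deterministic, and $|h|\les M^{-2}$, where $M$ is the size of the triad on which $D$ acts. The operator $A$ has the same form with $n=1$.

\section{Functional setting and multilinear estimates}\label{sec:est}

Since we work in the interaction representation, the Fourier restriction spaces of \cite{Bo93} are simply
\[
X^{s,b}=H^b((-1,1);h^s),
\]
with the restriction norm. We write $C_th^s=C([-1,1];h^s)$. From now on,
\[
s=-3\eps,\qquad\beta=\tfrac12-2\eps,\qquad\beta_1=\tfrac12-\eps,\qquad b=\tfrac12+\tfrac\eps2 .
\]
The point of this choice is that $2\beta+|s|<1<2\beta_1+|s|$. Let $\|A\|_*$ be the sum of $\sup_{|t|\le1}\|A(t)\|_{h^s\to h^s}$ and of the norms of $A$ on $X^{s,\beta}$ and $X^{s,-\beta}$. Finally, set
\[
G_k=1+\sum_a|g_{(a,k)}|,\qquad R=\sup_K\frac1K\Big(\sum_{|k|\le K}G_k^2\Big)^{1/2}.
\]

\begin{proposition}\label{prop:est}
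There are decompositions $Q_j=Q_j^\circ+Q_j^{\rm res}$, $j=1,2,3$, with the following properties.
\begin{enumerate}
\item[(i)] The random variable
\begin{align*}
\Xi_\ld={}&R^2+\|Z_2\|_{C_th^s}+\|Z_3\|_{X^{s,-\beta_1}}+\|Z_4\|_{X^{s,-\beta}}+L^{\eps/2}\|A\|_*\\
&+\|H\|_{X^{s,\beta_1}\to X^{s,-\beta_1}}+\sum_j\|Q_j^\circ\|_{X^{s,\beta}\to X^{s,-\beta}}
\end{align*}
satisfies $\Xi_\ld\preceq1$. Moreover, $\|Q_j^{\rm res}\|_{X^{s,0}\to X^{s,0}}\les R^2$, and
\begin{equation}\label{bilinear}
\|B(f,f')\|_{X^{s,-\beta}}\les\|f\|_{X^{s,\beta}}\|f'\|_{X^{s,\beta}}.
\end{equation}
\item[(ii)] Fix $\theta$ and $L$, and let $\ld\to\infty$. Then $Z_2,Z_3,Z_4,A,H,Q_j^\circ$ converge in the above norms, in every $L^p(\mu)$ with $p<\infty$. The operator $B$ converges in the norm of \eqref{bilinear}. If $R<\infty$, the $Q_j^{\rm res}$ converge strongly on $X^{s,0}$.
\item[(iii)] Fix $L$, and let $\theta\to\infty$. Then $Z_2,Z_3,Z_4$ tend to $0$ in the above norms, in probability and uniformly in $\ld$.
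\end{enumerate}
\end{proposition}

The proof uses four lemmas. The first one deals with the time variable. For a smooth function $T(t)$ with values in finite matrices, put $\|T\|_\infty=\sup_{|t|\le2}\|T(t)\|_{\ell^2\to\ell^2}$.

\begin{lemma}\label{lem:time}
Let $0<\gamma<\frac12$.
\begin{enumerate}
\item[(i)] On $X^{0,\gamma}$ and on $X^{0,-\gamma}$, the norm of $T$ is $\les\|T\|_\infty+\|T\|_\infty^{1-\gamma}\|\partial_tT\|_\infty^\gamma$.
\item[(ii)] If $T=\partial_t\wt T$, then $\|T\|_{X^{0,\gamma}\to X^{0,-\gamma}}\les\|T\|_\infty^{1-\gamma}\|\wt T\|_\infty^\gamma$.
\item[(iii)] $\|T\|^2_{X^{0,\gamma}\to X^{0,-\gamma}}\les\int\jb\tau^{1-4\gamma}\|\widehat{\chi T}(\tau)\|_{\ell^2\to\ell^2}^2\,d\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to bound $\chi T$ on the whole line. For (i), interpolate between $L^2$ and $H^1$, and use duality. For (ii), integration by parts shows that $\chi T$ maps $H^1$ to $H^{-1}$ with norm $\les\|\wt T\|_\infty$. Interpolate this with the $L^2$ bound. For (iii), write
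\[
\Big|\int\langle\chi Tf,f'\rangle\,dt\Big|\les\int\|\widehat{\chi T}(\tau)\|\int\|\widehat f(\tau')\|_{\ell^2}\|\widehat{f'}(\tau+\tau')\|_{\ell^2}\,d\tau'\,d\tau .
\]
Then apply Cauchy--Schwarz in $\tau$ and the product law $H^\gamma(\R)\cdot H^\gamma(\R)\subset H^{2\gamma-1/2}(\R)$.
\end{proof}

The next lemma is a case of the random tensor estimate of \cite{DNY2}. We include the short proof by decoupling and the non-commutative Khintchine inequality, as in \cite{Kaneshiro}. For $J\subset\{1,\dots,n\}$, let $\|h\|_J$ be the operator norm of the tensor $h(m,m',m_1,\dots,m_n)$, viewed as a matrix from the variables $(m',(m_j)_{j\in J})$ to the variables $(m,(m_j)_{j\notin J})$.

\begin{lemma}\label{lem:tensor}
Let $n\in\{1,2\}$, and let $h$ be deterministic and supported on modes of size at most $N$. Then the matrix $T_{mm'}=\sum h\,\wick{g_{m_1}\cdots g_{m_n}}$ satisfies $\|T\|_{\ell^2\to\ell^2}\preceq N^\nu\max_J\|h\|_J$.
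\end{lemma}

\begin{proof}
For independent standard real Gaussians $\xi_j$ and $d_1\times d_2$ matrices $T_j$, the tail bound \cite[Theorem 4.1.1]{Tropp} gives
\[
\Big\|\sum\xi_jT_j\Big\|\preceq\sqrt{\log(d_1+d_2)}\,\max\Big(\Big\|\sum T_j^*T_j\Big\|,\Big\|\sum T_jT_j^*\Big\|\Big)^{1/2}.
\]
This proves the case $n=1$, after we separate the two signs of $a_1$ and the real and imaginary parts of $g_{m_1}$. For $n=2$, let $g'$ be an independent copy of $g$. Then $g^\pm=(g\pm g')/\sqrt2$ are independent copies of $g$, and $\wick{g_{m_1}g_{m_2}}=2\E_{g'}[g^+_{m_1}g^-_{m_2}]$. By Jensen's inequality, it suffices to bound $\sum h\,g^+_{m_1}g^-_{m_2}$. Apply the case $n=1$ to $g^-$, and then to $g^+$.
\end{proof}

We always bound $\|h\|_J$ by Schur's test. To pass from fixed times to suprema in time, we use
\begin{equation}\label{sup}
\sup_{|t|\le2}\|T(t)\|^p\les\int_{-2}^2\big(\|T\|^p+\|T\|^{p-1}\|\partial_tT\|\big)\,dt
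\end{equation}
with $p$ large.

\begin{lemma}\label{lem:fixed}
Let $T$ be as in \eqref{form}, with $|h|\le\eta$. Suppose that, on the support of $h$, we have $|\Psi|\le\Lambda$, where $\Lambda\ge1$, and the modes $m,m',m_j$ have sizes at most $K,K',N_j\le N$. Then
\[
\|T\|_\infty\preceq(N\Lambda)^\nu\eta\cdot
\begin{cases}N_1,&n=1,\\ \min\big(N_1N_2,\ N(K+K')\big),&n=2.\end{cases}
\]
\end{lemma}

\begin{proof}
Any one of the modes is determined by the others. Schur's test therefore gives $\|h\|_J\les\eta N_1$ for $n=1$, and $\|h\|_J\les\eta N_1N_2$ for $n=2$. For $n=2$ it also gives the bounds $\eta KN$, $\eta KK'$ and $\eta K'N$ when $|J|=0$, $1$ and $2$. Apply Lemma~\ref{lem:tensor} to $T(t)$ and $\partial_tT(t)$, and use \eqref{sup}.
\end{proof}

The last lemma contains all the dispersive information that we need.

\begin{lemma}\label{lem:count}
The following bounds hold uniformly in $\tau\in\R$.
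\begin{enumerate}
\item[(i)] Fix charges $a_1,a_2$ and $\ell\in\Z^2$, with $\ell\ne0$ or $\kappa_{a_1}+\kappa_{a_2}\ne0$. There are $O(N^{1+\nu})$ pairs $m_1,m_2$ with these charges, of size at most $N$, such that $k_1+k_2=\ell$ and $|\tw_{m_1}+\tw_{m_2}-\tau|\le1$.
\item[(ii)] Fix a charge $a$, and let $F=\sum_{|k|\le N}f_k(t)e^{i(k\cdot x-t\tw_{(a,k)})}$. Then
\[
\|F\|_{L^4(\R\times\T^2)}\les\min\big(N^\nu\|f\|_{H^b(\R;\ell^2)},\ N^{6\eps}\|f\|_{H^\beta(\R;\ell^2)}\big).
\]
\item[(iii)] There are $O(N^\nu N_1N_2N_3N_4)$ quadruples of modes $m_j$, of sizes at most $N_j\le N$, such that $\sum m_j=0$ and $|\sum\tw_{m_j}-\tau|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:phase}(i), the polynomial $\kappa_{a_1}|k_1|^2+\kappa_{a_2}|\ell-k_1|^2$ lies in an interval of length $O(\log2N)$. In one coordinate of $k_1$, it is either quadratic, or affine with slope of modulus at least $2\min(1,|\kappa|)$. For each value of the other coordinate, this leaves $O(\log2N)$ choices.

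(ii) With $\omega$ in place of $\tw$, the first bound is Bourgain's $L^4$ estimate \cite{Bo93}, after a linear change of time. The factor $e^{-it\rho}$ costs $O(\log2N)$ in $H^b(\R;\ell^2)$. The Bernstein and Sobolev inequalities give $\|F\|_{L^4}\les N^{1/2}\|f\|_{H^{1/4}(\R;\ell^2)}$. Interpolation yields the second bound.

(iii) Fix the charges, and define $F_j$ as in (ii), with $f_k(t)=e^{-t^2}$ for $|k|\le N_j$. Then $\iint e^{it\tau}F_1F_2F_3F_4\,dx\,dt$ is a sum of positive terms, and each quadruple to be counted contributes $\gtrsim1$. Apply H\"older's inequality and (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:est}]
We use two standard facts \cite{Janson}. A Wick-ordered sum with coefficients $h$ has second moment $\les\sum|h|^2$. Also, all moments of a Gaussian polynomial of fixed degree with values in a Hilbert space are comparable. On a block of size $N$, passing from $\ell^2$ to $h^s$ costs at most $N^{3\eps}$ in an operator norm.

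\medskip
\noindent\textit{Step 1. The terms $R$, $Z_2$ and $A$.}
We have $K^{-2}\big|\sum_{|k|\le K}(|g_{(a,k)}|^2-1)\big|\preceq K^{-1}$. Summing over $K$ gives $R\preceq1$.

Let $N>L$ and $\Lambda=N^2+\theta$. At a fixed time, the part of $Z_2$ carried by triads of size $N$ is $\preceq N^{2+s}\Lambda^{-1}$ in $h^s$, and its time derivative is $\preceq N^{2+s}$. By \eqref{sup}, its norm in $C_th^s$ is
\begin{equation}\label{Z2}
\preceq N^{2+s}\Lambda^{-1+\nu}\les N^{-\eps}\theta^{-\eps/2}.
\end{equation}
Next, Lemma~\ref{lem:fixed} gives
\begin{equation}\label{AN}
\|A_N\|_\infty\preceq N\Lambda^{-1+\nu}\les N^{-1+\nu},\qquad\|\partial_tA_N\|_\infty\preceq N\Lambda^\nu .
\end{equation}
By Lemma~\ref{lem:time}(i), $\|A_N\|_*\preceq N^{1+3\eps}\Lambda^{\beta-1+\nu}\les N^{-\eps+\nu}$. Summing over $N>L$, we obtain $\|A\|_*\preceq L^{-\eps/2}$.

\medskip
\noindent\textit{Step 2. Unbalanced cubic operators.}
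Consider the block $T=V_NA_M$ of $H$, where $N\ge C_0M$. Its output has size $\sim N$, and its input has size at most $M$. By Lemma~\ref{lem:phase}(iii), $|\Psi|\sim N^2$. Let $\wt T$ be the primitive of $T$ with coefficients $h/(i\Psi)$. Lemma~\ref{lem:fixed} gives $\|T\|_\infty\preceq N^{1+\nu}M^{-1}$ and $\|\wt T\|_\infty\preceq N^{-1+\nu}M^{-1}$. By Lemma~\ref{lem:time}(ii),
\[
\|T\|_{X^{s,\beta_1}\to X^{s,-\beta_1}}\preceq N^sM^{-s}\cdot N^{1-2\beta_1+\nu}M^{-1}=N^{-\eps+\nu}M^{-1+3\eps}.
\]
This is summable, which proves the bound for $H$.

Now consider the block $T$ of $Q_2$ in which the triad of $Z_2$ has size $M$ and the input has size $N\ge C_0M$. Again $|\Psi|\sim N^2$. Both Gaussian modes have size at most $M$, so $\|T\|_\infty\preceq N^\nu$ and $\|\wt T\|_\infty\preceq N^{-2+\nu}$. The norm from $X^{s,\beta}$ to $X^{s,-\beta}$ is thus $\preceq N^{-2\beta+3\eps+\nu}$, which is summable. We include these blocks in $Q_2^\circ$.

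\medskip
\noindent\textit{Step 3. Balanced cubic operators.}
The operator $Q_1$ and the rest of $Q_2$ have the form \eqref{form} with $|h|\les N^{-2}$, where $N$ is the size of $(m,m',m_1,m_2)$. For $j=1,2$, we let $Q_j^{\rm res}$ consist of the terms with $k'+k_1=0$ or $k'+k_2=0$. The other terms go into $Q_j^\circ$.

\smallskip
\noindent\textbf{Case A: resonant terms.}
Here $\{k_1,k_2\}=\{k,-k'\}$. Since $G_{-k'}=G_{k'}$,
\begin{equation}\label{res}
|Q_j^{\rm res}(t)_{mm'}|\les\frac{G_kG_{k'}}{(\jb k+\jb{k'})^2}.
\end{equation}
By Cauchy--Schwarz, the block of this majorant from size $K'$ to size $K$ has norm $\les R^2(K/K')^sKK'(K+K')^{-2}$ on $h^s$. Since $|s|<1$, Schur's test over $K,K'$ shows that the majorant has norm $\les R^2$ on $h^s$.

\smallskip
\noindent\textbf{Case B: $k'+k_1\ne0$ and $k'+k_2\ne0$.}
Let $T$ be the block of size $N$. The matrix $\widehat{\chi T}(\tau)$ has coefficients $h_\tau=h\,\widehat\chi(\tau-\Psi)$. Fix one of the pairs $(m',m_1)$, $(m,m_2)$, $(m',m_2)$, $(m,m_1)$. The two remaining modes, with $m$ replaced by $-m$, then have a fixed \emph{nonzero} total frequency. By Lemma~\ref{lem:count}(i) and the decay of $\widehat\chi$, the sum of $|h_\tau|$ over these two modes is $O(N^{-1+\nu})$. Hence $\|h_\tau\|_J\les N^{-1+\nu}$ if $|J|=1$.

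If only $m$ or only $m'$ is fixed, there are $O(N^2)$ further choices of $m_1$, and the sum of $|h_\tau|$ is $O(N^{1+\nu})$. If the other three modes are fixed, it is $O(N^{-2})$. Hence $\|h_\tau\|_J\les N^{-1/2+\nu}$ if $|J|=0$ or $2$.

By Lemma~\ref{lem:tensor}, $\|\widehat{\chi T}(\tau)\|\preceq N^{-1/2+\nu}$. For $|\tau|\gg N^2$ we also have the bound $|\tau|^{-10}$, because $|\Psi|\les N^2$. Since $1-4\beta=-1+8\eps$, Lemma~\ref{lem:time}(iii) and Minkowski's inequality give
\[
\|T\|_{X^{s,\beta}\to X^{s,-\beta}}\preceq N^{3\eps}N^{-1/2+8\eps+\nu},
\]
which is summable.

\medskip
\noindent\textit{Step 4. The operator $Q_3$.}
We take $Q_3^{\rm res}=0$. Since $\Sigma=\E[AV]$, the divergent contraction cancels:
\[
Q_3=\sum_M\big(\E[AV_{<C_0M}]-\wick{AV_{\ge C_0M}}\big)A_M .
\]
By \eqref{AN}, $A_M$ maps $h^s$ to $\ell^2$ with norm $\preceq M^{-1+3\eps+\nu}$, uniformly in time. Its output has size at most $M$. The multiplier $\E[AV_{<C_0M}]$ is bounded by $C\sum_{|q|\les M}\jb q^{-2}\les\log2M$, so its contribution is summable.

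Consider $\wick{AV_{\ge C_0M}}$ on inputs of size at most $M$. Take the block with output of size $K$ and overall size $N$. The output of $V_{\ge C_0M}$ has size comparable to that of its Gaussian mode. Thus the triad of $A$ has size $\sim N$, and $|h|\les N^{-2}$. By Lemma~\ref{lem:fixed}, the block maps $\ell^2$ to $h^s$ with norm $\preceq K^sN^{-1+\nu}(K+M)$, uniformly in time. As $K,M\le N$,
\[
K^sN^{-1+\nu}(K+M)M^{-1+3\eps+\nu}\les N^{-2\eps}.
\]
Summing, and using H\"older's inequality in $\mu$, we find $\|Q_3\|_{X^{s,0}\to X^{s,0}}\preceq1$.

\medskip
\noindent\textit{Step 5. The term $Z_3$.}
We have $(Z_3)_m=\sum h\,e^{it\Psi}\wick{g_{m_1}g_{m_2}g_{m_3}}$, where $m=m_1+m_2+m_3$ and $\Psi=\tw_m-\sum\tw_{m_j}$. Here $|h|\les M^{-2}$, and $M$ is the size of the triad with inputs $m_2,m_3$. Computing the second moment of $\widehat{\chi Z_3}(\tau)$ and integrating in $\tau$ gives
\[
\E\|Z_3\|^2_{X^{s,-\beta_1}}\les\sum\jb k^{2s}M^{-4}\jb\Psi^{-2\beta_1}.
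\]
Let $K$ and $N$ be the sizes of $m$ and $m_1$. If $N\ge C_0M$, then $K\sim N$ and $|\Psi|\sim N^2$. Such a block contributes
\[
\les N^{2s}M^{-4}\cdot N^2M^4\cdot N^{-4\beta_1}=N^{-2\eps}.
\]
If $N<C_0M$, all sizes are $\les M$, and $|\Psi|\les M^2$. We apply Lemma~\ref{lem:count}(iii) on each unit interval of values of $\Psi$. The block then contributes
\[
\les K^{2s}M^{-4}\cdot KM^{3+\nu}\cdot M^{2-4\beta_1}\les M^{-2\eps+\nu}.
\]
Both bounds are summable over the dyadic parameters.

\medskip
\noindent\textit{Step 6. The term $Z_4$.}
We expand $B(Z_2,Z_2)$ and $AZ_3$ in Wick products. In $AZ_3$, let $g_{m_0}$ be the Gaussian of $A$, and keep the labels of Step~5. The contraction of $g_{m_0}$ with $g_{m_1}$ is $\E[AV]Z_2$, which cancels $\Sigma Z_2$. The double contractions in $B(Z_2,Z_2)$ vanish, since they would force $m=0$. Three kinds of terms remain.

\smallskip
\noindent\textbf{Case A: one contraction.}
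Let $n_1,n_2$ be the frequencies of the two unpaired Gaussians, so that $k=n_1+n_2$. Put $d=\jb{n_1}+\jb{n_2}$, and let $\pm q$ be the paired frequencies. Both triads on which $D$ acts contain $\pm q$. Each also contains one of the frequencies $k,n_1,n_2$, and not the same one. Any two of these three frequencies control $d$. Hence the coefficient is bounded by
\[
C\sum_q(\jb q+d)^{-2}\jb q^{-2}\les d^{-2}\log(2d).
\]
At a fixed time, the second moment in $h^s$ is $\les\sum_{n_1,n_2}\jb k^{2s}d^{-4}\log^2(2d)<\infty$.

\smallskip
\noindent\textbf{Case B: the term $\wick{B(Z_2,Z_2)}$.}
The sum of $M^{-4}$ over the triads with output frequency $\ell$, where $M$ is their size, is $O(\jb\ell^{-2})$. At a fixed time, the second moment in $h^s$ is therefore
\[
\les\sum_{k,\ell}\jb k^{2s}\jb\ell^{-2}\jb{k-\ell}^{-2}\les\sum_k\jb k^{2s-2}\log(2+|k|)<\infty .
\]

\smallskip
\noindent\textbf{Case C: the term $\wick{AZ_3}$.}
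With $\Psi=\tw_m-\sum_{j=0}^3\tw_{m_j}$, the second moment in $X^{s,-\beta}$ is
\[
\les\sum_{m,m_0}\jb k^{2s}(\jb k+\jb{k_0})^{-4}\sum_M M^{-4}\sum_{m_1}\sum_{m_2}\jb\Psi^{-2\beta}.
\]
For given $m,m_0,M$, there are $O(M^2)$ choices of $m_1$, and each of them fixes $m_2+m_3$. The innermost sum has $O(M^2)$ terms. By \eqref{kappas} and Lemma~\ref{lem:count}(i), only $O(M^{1+\nu})$ of them have $\Psi$ in a given unit interval. This sum is thus $\les M^{2-2\beta+\nu}\le M^{3/2}$. The total is $\les\sum_k\jb k^{2s-2}\sum_MM^{-1/2}<\infty$.

\medskip
\noindent\textit{Step 7. The bilinear estimate.}
Extend $f,f'$ to $\R$ and test $B(f,f')$ against $f''\in H^\beta(\R;h^{-s})$. Fix the charges and the sizes of the three modes, and let $N$ be the largest size. The resulting form is a multiple of $\iint F\,F'\,\overline{F''}\,dx\,dt$, with functions as in Lemma~\ref{lem:count}(ii).

If $N\ge L_0$, then $|\Phi|\gtrsim N^2$, so one of $f,f',f''$ has time frequency $\gtrsim N^2$. We place that factor in $L^2$, which gains $N^{-2\beta}$, and the other two in $L^4$. Including the weights, the block has norm $\les N^{-2\beta+12\eps+6\eps}\le N^{-1/2}$. If $N<L_0$, H\"older's inequality suffices. Summation gives \eqref{bilinear} and completes the proof of (i).

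\medskip
\noindent\textit{Step 8. Convergence.}
Apart from \eqref{res}, every bound above was obtained by summing a convergent majorant that is independent of $\ld$ and $\theta$. So the terms involving a mode of size greater than $N$, paired or not, have a total contribution that tends to $0$ as $N\to\infty$, uniformly in $\ld$ and $\theta$. The other terms are finite in number. As $\ld\to\infty$, their coefficients and phases converge, by Lemma~\ref{lem:phase}(i). This proves the norm convergence in (ii). The entries of $Q_j^{\rm res}(t)$ also converge, so the strong convergence follows from \eqref{res} by dominated convergence.

Finally, each of the finitely many remaining coefficients of $Z_3$ and $Z_4$ is $O(\theta^{-1})$. Together with \eqref{Z2}, this gives (iii).
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We begin with the local theory for the gauged system. The index $\ld=\infty$ refers to the limits in Lemmas~\ref{lem:phase} and~\ref{lem:contraction} and in Proposition~\ref{prop:est}(ii). Put
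\[
\delta=L^{-12/\eps},
\]
and define
\[
\mathcal F_\ld(w)=-(1+A(0))^{-1}Z_2(0)+\chi(t/\delta)\int_0^t\big(Z_3+Hw+(1+A)^{-1}\mathcal R(w)\big)\,dt' .
\]

\begin{proposition}[Local theory for the gauged system]\label{prop:local}
Let $L$ be large, and let $\ld\le\infty$. The event $\{\Xi_\ld<L^{\eps/4}\}$ has probability at least $1-\delta^2$. On this event, $\mathcal F_\ld$ maps the ball of radius $L$ in $X^{s,b}$ into itself, with Lipschitz constant at most $\frac12$. If $\ld<\infty$, its fixed point $w^\ld$ gives, through \eqref{gauge}, the solution of \eqref{inter} on $[-\delta,\delta]$.
\end{proposition}

\begin{proof}
The probability bound follows from Proposition~\ref{prop:est}(i) and Markov's inequality with a large moment. On the event, $\|A\|_*\le L^{-\eps/4}\le\frac12$. Thus $1+A$ is invertible on $X^{s,-\beta}$, and $1+A(0)$ is invertible on $h^s$, with inverses of norm at most $2$. Also $\|\wt w\|_{X^{s,\beta}}\les\|w\|_{X^{s,b}}$.

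We have $\|z\|_{h^{s-1}}\les R$ and $\|\Pi_Lz\|_{\ell^2}\le RL$. By Young's inequality,
\[
\|B^{\rm lo}(f,f')\|_{h^s}\les L\|\Pi_Lf\|_{\ell^2}\|\Pi_Lf'\|_{\ell^2}.
\]
We combine these bounds with \eqref{r} and Proposition~\ref{prop:est}(i). On the ball, the integrand in $\mathcal F_\ld$ then has norm $O(L^5)$ in $X^{s,-\beta_1}$, and Lipschitz constant $O(L^4)$. By \cite[Lemma 2.1]{GTV},
\[
\Big\|\chi(t/\delta)\int_0^tF\,dt'\Big\|_{X^{s,b}}\les\delta^{1-b-\beta_1}\|F\|_{X^{s,-\beta_1}}=L^{-6}\|F\|_{X^{s,-\beta_1}}.
\]
The constant term of $\mathcal F_\ld$ has norm $O(L^{\eps/4})$. So $\mathcal F_\ld$ is a contraction for large $L$.

If $\ld<\infty$, the fixed point is continuous and supported in $\M_\ld$. It solves \eqref{GSHG} on $(-\delta,\delta)$ with the required initial value. Lemma~\ref{lem:gauged} and uniqueness for the ordinary differential equation \eqref{inter} complete the proof.
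\end{proof}

Long times are reached through the invariance of the Galerkin flows, as in \cite{Bo94}. The next lemma allows us to do this without a stability estimate. Its proof is given in Subsection~\ref{sec:comp}.

\begin{lemma}\label{lem:comp}
Let $E,E'\subset\HH^\sigma$ be Borel sets. Let $f_\ld:\HH^\sigma\to\HH^\sigma$ preserve $\mu$ and converge in measure on $E$ to $f$. Let $\varphi_\ld$ be measurable maps from $\HH^\sigma$ to a separable Banach space, converging in measure on $E'$ to $\varphi$. Then
\begin{equation}\label{sub}
\mu(E\cap f^{-1}(Y))\le\mu(Y)\qquad\text{for every Borel set }Y,
\end{equation}
and $\varphi_\ld\circ f_\ld\to\varphi\circ f$ in measure on $E\cap f^{-1}(E')$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)--(iii)}]
Fix $\theta$ and a large $L$, and let $E=\{\Xi_\infty<L^{\eps/4}\}$. By Proposition~\ref{prop:est}(ii), every sequence $\ld\to\infty$ has a subsequence along which all the objects in $\Xi_\ld$ converge almost surely. At almost every point of $E$, we then have $\Xi_\ld<L^{\eps/4}$ for large $\ld$ in this subsequence. Moreover, $\mathcal F_\ld(w)\to\mathcal F_\infty(w)$ for each $w$. This uses the uniform bounds, the strong convergence of $Q_j^{\rm res}$, and Lemma~\ref{lem:contraction}. Therefore
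\[
\|w^\ld-w^\infty\|_{X^{s,b}}\le2\|\mathcal F_\ld(w^\infty)-\mathcal F_\infty(w^\infty)\|_{X^{s,b}}\to0 .
\]
Recall that $X^{s,b}\subset C_th^s$, that $\tw$ converges pointwise, and that $\Pi_\ld g\to g$ in $h^\sigma$. It follows that, in measure on $E$,
\begin{equation}\label{local}
\Theta^\ld_tg\longrightarrow e^{-it\tw}\big(g+Z_2+(1+A)w^\infty\big)\qquad\text{in }C([-\delta,\delta];\HH^\sigma),
\end{equation}
where the objects on the right are those with $\ld=\infty$.

Let $f$ be the limit of $\Theta^\ld_\delta$ on $E$. Put $E_1=E$ and $E_{j+1}=E\cap f^{-1}(E_j)$. By \eqref{sub}, $\mu(E_j^c)\le j\delta^2$. Since $\Theta^\ld_{t+\delta}=\Theta^\ld_t\circ\Theta^\ld_\delta$, Lemma~\ref{lem:comp} and induction show that $\Theta^\ld$ converges in $C([0,j\delta];\HH^\sigma)$, in measure on $E_j$.

Given $T$, we thus have convergence on $[0,T]$ outside a set of measure at most $(T+\delta)\delta$. Letting $L\to\infty$ shows that $\Theta^\ld$ is Cauchy in probability in $C([0,T];\HH^\sigma)$. Negative times are treated in the same way. Since $(1-\Pi_\ld)g\to0$ in $h^\sigma$, this proves (i).

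Now apply Lemma~\ref{lem:comp} with $E=E'=\HH^\sigma$. Using \eqref{sub} for $Y$ and for its complement shows that $\Theta_t$ preserves $\mu$. The second assertion of the lemma shows that, for each $t'$, almost surely $\Theta_{t+t'}=\Theta_t\circ\Theta_{t'}$ for all $t$. This proves (ii).

By \eqref{local}, $\Theta_tg-e^{-it\tw}g\in C([-\delta,\delta];h^s)$ for almost every $g\in E$. By (ii), the points $\Theta_{j\delta}g$ with $|j|\le T/\delta$ all have this property, except for $g$ in a set of measure $O((T+1)\delta)$. The group $e^{-it\tw}$ is strongly continuous on $h^s$, so these pieces combine to give $\Theta_tg-e^{-it\tw}g\in C([-T,T];h^s)$. Let $L\to\infty$, and then take a sequence of values $\eps\to0$. This proves (iii), with $\rho^u(k)=\rho_{(1,k)}$ and $\rho^v(k)=\rho_{(2,k)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:triv}}
Write $c^u_\ld(\theta),c^v_\ld(\theta)$ for the constants \eqref{counter}. The function $\theta-2c_\ld^u(\theta)-c^v_\ld(\theta)$ increases from $-\infty$ to $+\infty$ on $(0,\infty)$. So there is a unique $\theta_\ld>0$ such that
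\[
\theta_\ld=\theta_0+2p_\ld+q_\ld,\qquad p_\ld:=c^u_\ld(\theta_\ld),\quad q_\ld:=c^v_\ld(\theta_\ld).
\]
If $\theta_\ld$ were bounded along a subsequence, the right-hand side would diverge along it. Hence $\theta_\ld\to\infty$. Since $p_\ld\sim q_\ld$, both tend to $+\infty$. A direct computation shows that $(e^{itp_\ld}u^\ld,e^{2itp_\ld}v^\ld)$ solves \eqref{SHGl} with $\theta=\theta_\ld$. We use this value of $\theta$ for the rest of the proof.

Fix a large $L$. On the event $\{\Xi_\ld<L^{\eps/4}\}$, Proposition~\ref{prop:local} gives
\begin{align*}
\|w^\ld\|_{X^{s,b}}\le2\|\mathcal F_\ld(0)\|_{X^{s,b}}\les{}&\|Z_2\|_{C_th^s}+\|Z_3\|_{X^{s,-\beta_1}}+\|Z_4\|_{X^{s,-\beta}}\\
&+\|r(z+Z_2)\|_{X^{s,0}}+\|B^{\rm lo}(z,z)\|_{X^{s,-\beta}} .
\end{align*}
The first four terms tend to $0$ in probability, by Proposition~\ref{prop:est}(iii) and \eqref{r}. So does the last one, which is a finite sum of exponentials $e^{it\Phi}$ with $|\Phi|\to\infty$. Hence, for every $\eta>0$,
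\[
\limsup_{\ld\to\infty}\ \mu\Big(\sup_{|t|\le\delta}\|\Pi_\ld\Theta^\ld_tg-e^{-it\tw}\Pi_\ld g\|_{h^s}>\eta\Big)\le\delta^2 .
\]
The flow $\Theta^\ld_t$ preserves $\mu$, and $e^{-it\tw}$ is an isometry. By the triangle inequality, the same bound therefore holds on $[-T,T]$, with $O((T+1)\delta)$ in place of $\delta^2$. Now let $L\to\infty$.

By Lemma~\ref{lem:phase}(i), $\rho_m\to0$ for each $m$. Thus $e^{-it\tw}\Pi_\ld g-e^{-it\omega}g\to0$ in $C([-T,T];h^\sigma)$. We conclude that
\[
\big(e^{itp_\ld}u^\ld-e^{it\Delta}u_0,\ e^{2itp_\ld}v^\ld-e^{it(\kappa\Delta+\theta_\ld)}v_0\big)\to0
\]
in probability. Since $2p_\ld-\theta_\ld=-q_\ld-\theta_0$, this is the stated convergence. The last assertion follows from the Riemann--Lebesgue lemma. \qed

\subsection{Proof of Lemma~\ref{lem:comp}}\label{sec:comp}
For open $Y$, Fatou's lemma along an almost everywhere convergent subsequence gives \eqref{sub}. Outer regularity extends it to Borel sets.

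Let $\eta>0$. By Lusin's theorem, there is a compact set $\mathcal K\subset E'$ on which $\varphi$ is continuous, with $\mu(E'\setminus\mathcal K)<\eta$. Choose an open set $O\supset\mathcal K$ with $\mu(O\setminus\mathcal K)<\eta$. By \eqref{sub}, $f\in\mathcal K$ on $E\cap f^{-1}(E')$, outside a set of measure at most $\eta$. Where $f\in\mathcal K$, we have $f_\ld\in O$ outside a set of measure $o(1)$. Since $f_\ld$ preserves $\mu$, we even have $f_\ld\in\mathcal K$ there, outside a set of measure $\eta+o(1)$.

On the remaining set, $\varphi(f_\ld)-\varphi(f)\to0$ in measure, by uniform continuity on $\mathcal K$. Also, $\varphi_\ld(f_\ld)-\varphi(f_\ld)\to0$ in measure on this set, because $f_\ld$ preserves $\mu$. Let $\eta\to0$. \qed

\appendix

\section{Nonlinearity of the limiting flow}\label{app}

We prove Theorem~\ref{thm:main}(iv). Take $\ld=\infty$, $m=(2,0)$ and $w=w^\infty$. By \eqref{local}, almost surely on $E$,
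\begin{equation}\label{mean}
e^{it\tw_m}\widehat v(t,0)=g_m+(Z_2)_m+w_m+(Aw)_m,\qquad|t|\le\delta .
\end{equation}
We show that the second term on the right is rougher in time than the others. Constants may now depend on $\theta$.

Almost surely, $|g_{m_1}|\le C(g)\jb{k_1}^\eps$ for all $m_1$. After extending $w$ to $\R$, we can therefore write
\[
(A_Nw)_m=\sum_{m'}c_{m'}(t)e^{it\Phi_{m'}},\qquad\|c\|_{H^b(\R;\ell^2)}\les C(g)N^{-2+4\eps}\|w\|_{X^{s,b}},
\]
with $O(N^2)$ terms and $|\Phi_{m'}|\les N^2$. Since $2b>1$, \eqref{kappas} and Lemma~\ref{lem:count}(i) give
\[
\sup_\tau\sum_{m'}\frac{\jb\tau^{2b}}{\jb{\tau-\Phi_{m'}}^{2b}}\les N^{4b+1+\nu}.
\]
By Cauchy--Schwarz on the Fourier side,
\[
\|(A_Nw)_m\|_{H^b}\les N^{2b+1/2+\nu}\|c\|_{H^b(\R;\ell^2)}\les C(g)N^{-1/4}\|w\|_{X^{s,b}}.
\]
Hence $w_m+(Aw)_m\in H^b((-1,1))$.

On the other hand,
\[
(Z_2)_m=-\sum_{|q|>L}\frac{e^{it\Phi_q}}{\Phi_q}g_{(1,q)}g_{(1,-q)},\qquad\Phi_q=\Phi_{-q},\quad|\Phi_q|\sim|q|^2 .
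\]
Fix a nonzero $\psi\in C_c^\infty((-\delta,\delta))$, and set
\[
J_n=\int_{|\tau|\le n}\jb\tau^{2b}\big|\widehat{\psi(Z_2)_m}(\tau)\big|^2d\tau.
\]
By orthogonality, $\E J_n<\infty$, and $\E J_n\to\infty$ because $\sum_q\jb q^{4b-4}=\infty$. Equivalence of moments and the Paley--Zygmund inequality give $\mu(J_n\ge\frac12\E J_n)\ge c_0$, for an absolute constant $c_0>0$. Thus $\psi(Z_2)_m\notin H^b(\R)$ with probability at least $c_0$.

Choose $L$ so large that $\delta^2<c_0$. Then this event meets $E$ in a set of positive measure. On that set, \eqref{mean} shows that $\psi\,\widehat v(\cdot,0)\notin H^b(\R)$, so $\widehat v(\cdot,0)$ is not $C^1$. \qed

\end{document}
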